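\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\fg{{\mathfrak g}}\def\ft{{\mathfrak t}}\def\fn{{\mathfrak n}}
\def\fsp{{\mathfrak{sp}}}\def\fsl{{\mathfrak{sl}}}\def\fgl{{\mathfrak{gl}}}
\def\cD{{\mathcal D}}\def\cF{{\mathcal F}}\def\cW{{\mathcal W}}
\def\FF{{\mathbb F}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\BA{{\mathbb A}}
\DeclareMathOperator{\capa}{cap}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\res}{res}
\newcommand\rem{{\medskip\noindent{\em Remark}.}\hspace{2mm}}

\begin{document}
\title[The modular Gelfand--Kirillov conjecture]{The modular Gelfand--Kirillov conjecture and the symplectic Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

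\begin{abstract}
We show that for $n\ge 4$, in every odd characteristic, the enveloping skew field of $\fsp_{2n}$ is not a Weyl skew field over its Harish-Chandra centre, even stably. Its centre is rational over the Harish-Chandra centre, so the obstruction that Premet used for the other types does not apply. We replace it with a Galois cohomology class of degree three, which is unramified at the valuations where the skew field is sufficiently wildly ramified.
\end{abstract}

\maketitle

\section{Introduction}

Gelfand and Kirillov \cite{GK} conjectured that the skew field of fractions $D(\fg)$ of the enveloping algebra of an algebraic Lie algebra is a Weyl skew field. The statement makes sense in characteristic $p$, where $D(\fg)$ is finite dimensional over its centre. There Bois \cite{Bo}, building on \cite{PT}, proved it for $\fgl_n$, and for $\fsl_n$ when $p\nmid n$. Premet \cite{Pr}, using \cite{Ta,CKPR}, found an obstruction for $p\gg 0$ in all types other than $A$, $C$ and $G_2$, and deduced counterexamples in characteristic zero. His obstruction is that the centre of $D(\fg)$ is not rational over the Harish-Chandra centre, and it vanishes in type $C$. Gavrish \cite{Ga} recently proved that in characteristic zero the conjecture fails in every type but $A$. His proof relies on the characteristic being zero, and a counterexample in characteristic zero does not yield one modulo $p$. This left the modular problem in type $C$ open.

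Here we answer it negatively in all ranks at least four and all odd characteristics.

Let $k$ be algebraically closed of characteristic $p>2$, let $G$ be a simple, simply connected group over $k$, and let $\fg$ be its Lie algebra. Write $K_0$ for the fraction field of the Harish-Chandra centre $U(\fg)^G$. For a field $K$, let $A_r(K)$ be the $r$-th Weyl algebra and $D_{r,l}(K)$ the skew field of fractions of $A_r(K)[T_1,\dots,T_l]$. We say that $D(\fg)$ is {\it stably Weyl over $K_0$} if for some $r,l,r',l'$ there is an isomorphism of $K_0$-algebras
$$
{\rm Frac}\big(U(\fg)\otimes A_r(k)[T_1,\dots ,T_l]\big)\simeq D_{r',l'}(K_0).
$$
Our main result, Theorem \ref{main}, is the following.

\begin{quote}{\it For $n\ge 4$ and every odd $p$, the skew field $D(\fsp_{2n})$ is not stably Weyl over $K_0$.}\end{quote}

In characteristic zero $K_0$ is the whole centre, so linearity over $K_0$ is no restriction. In characteristic $p$ it is part of the statement. This is the form of the conjecture that reduction modulo $p$ produces, see the proof of \cite[Theorem 2.1]{Pr}. We make no claim about isomorphisms that do not respect $K_0$.

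The proof adapts the unramified cohomology of Colliot-Th\'el\`ene and Ojanguren \cite{CO}. Since the centre is rational, a class that is unramified everywhere is constant. We ask only that the class be unramified at the valuations where the skew field stays close to a division algebra over the strict henselization. For a Weyl skew field these valuations can be pushed to infinity by translations, in the manner of Berkovich's contractions \cite{Be}, and this forces the class to be constant on them. For $\fsp_{2n}$ we exhibit a class that is not. Leading terms in Weyl skew fields are also compared, in a different way, in \cite{Ga}.

\subsection*{Overview} In \S\ref{obs} we establish the obstruction. In \S\ref{odd} we use the odd symplectic subalgebra to control the relevant valuations for $\fsp_{2n}$. The class is defined in \S\ref{class}, where we prove that it is unramified, and in \S\ref{inf} we find a valuation at which it does not vanish. In \S\ref{concl} we conclude, and observe that Premet's counterexamples persist in every good characteristic.

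\medskip
\noindent{\it Notation}: All fields contain $k$, so $-1$ is a square. We write $a\sim b$ when $a/b$ is a square, $H^q(L)$ for $H^q(L,\ZZ/2)$, and $(a_1,\dots,a_q)$ for symbols. Thus $(a,a)=0$, and $(a,b)=0$ if and only if $b$ is a norm from $L(\sqrt a)$. We let $\wp(x)=x^p-x$, and $f^*(x)=f(-x)$ for a polynomial $f$. For $a,b$ in a commutative $k$-algebra, $\cW(a,b)$ is the Azumaya algebra of degree $p$ with generators $\mathsf x,\mathsf y$ and relations $[\mathsf y,\mathsf x]=1$, $\mathsf x^p=a$, $\mathsf y^p=b$.

\section{Valuations on Weyl skew fields}\label{obs}

Valuations may have any rank. Let $L$ be henselian, with residue field $\kappa$ and value group $\Gamma$. Principal units are squares, and $H^*(\kappa)$ embeds in $H^*(L)$. We call a class {\it unramified} if it lies in this subring. If $L$ is not henselian we first pass to its henselization; an unramified class then has a {\it value} in $H^*(\kappa)$. We use two standard facts.
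\begin{itemize}
\item[(V1)] If $L$ is henselian and the values of $\pi_1,\dots,\pi_d$ form a basis of $\Gamma/2\Gamma$, the products of distinct classes $(\pi_i)$ form a basis of $H^*(L)$ over $H^*(\kappa)$ \cite[\S 3]{Wa}.
\item[(V2)] A class over a rational function field $\kappa(\sigma)$ that is unramified at all places over $\kappa$ comes from $\kappa$ \cite[\S 6.9]{GS}.
\end{itemize}

\begin{definition}
Let $B$ be a central simple algebra over a valued field $L$ with strict henselization $L^{sh}$. Write $B\otimes L^{sh}\simeq M_m(\Delta)$, where $\Delta$ is a division algebra. The capacity of $B$ is $\capa(B)=m$.
\end{definition}

Let $L=\kappa((t))$, with its usual valuation $v$. For $\rho=a/b\in\QQ$ in lowest terms, $b>0$, consider the Gauss valuation on $L(s)$,
$$w_\rho\Big(\sum h_is^i\Big)=\min_i\big(v(h_i)+i\rho\big).$$
Its residue field is $\kappa(\sigma)$, where $\sigma$ is the residue of $s^b/t^a$. A {\it refinement} of $w_\rho$ is its composite with a place of $\kappa(\sigma)$ over $\kappa$.

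\begin{lemma}\label{gauss}
Let $B$ be a central simple $L$-algebra whose degree is a power of $p$. At $w_\rho$ and at each of its refinements, $\capa(B\otimes L(s))\le\capa(B)$.
\end{lemma}

\proof The strict henselization at a refinement embeds in the one at $w_\rho$, so we need only treat $w_\rho$. Let $M=L^{sh}$ and $B\otimes M=M_m(\Delta)$. We must show that $\Delta$ remains a division algebra over $M(s)^{sh}=L(s)^{sh}$.

The valuation of $M$ extends to $\Delta$. The residue ring $\overline\Delta$ is a finite dimensional division algebra over a separably closed field, hence a purely inseparable field extension of it. A uniformizer $\pi$ of $\Delta$ therefore acts trivially on $\overline\Delta$ by conjugation, and $\gr\Delta=\overline\Delta[\pi^{\pm1}]$ is commutative. The degree of $M(\pi)/M$ is a power of $p$, and so is its ramification index. Thus each homogeneous element of $\gr\Delta$ has a $p^e$-th power in $\gr M$ for some $e$.

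The formula for $w_\rho$ defines a valuation on the division algebra $\Delta\otimes M(s)$, whose graded ring is the graded fraction field of $(\gr\Delta)[s]$. Its residue ring is then a purely inseparable field extension of the residue field of $M(s)$. By Morandi's theorem \cite{Mo}, a valued division algebra remains a division algebra, with the same residue ring, over the henselization of its centre. A further finite unramified extension tensors the graded ring with a separable extension of the residue field of the centre. The result is still a domain, since separable and purely inseparable extensions are linearly disjoint. \qed

\medskip
Now let $\cD=D_{r,l}(K)$. Its centre is a rational function field $\cF=K(Y_1,\dots,Y_{2r+l})$, and $\cD=\bigotimes_{i\le r}\cW(Y_i,Y_{r+i})$. Fix an integer $m$. A {\it test field} is a henselian valued field $L\supset\cF$, whose valuation is trivial on $K$, such that $\capa(\cD_L)\le m$.

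\begin{theorem}\label{obstruction}
Suppose that a symbol $\gamma=(g_1,\dots,g_q)\in H^q(\cF)$ is unramified over every test field. Then over every test field of the form $\kappa((t))$, it comes from $H^q(K)$.
\end{theorem}

\proof Let $L=\kappa((t))$ be a test field. Write each $g_i$ as a quotient of polynomials. Give the variables $Y_i$ positive integer degrees $\ell_i$ such that the finitely many monomials that occur have distinct degrees, and define a $K$-embedding
$$j:\cF\to L(s),\qquad j(Y_i)=Y_i+s^{p\ell_i}.$$
Then $j(g_i)$ is a quotient of two polynomials in $s$, whose leading coefficients lie in $K$ and whose constant terms have quotient $g_i$.

Translating the generators shows that $\cW(a+\alpha^p,b+\beta^p)\simeq\cW(a,b)$. So the base change of $\cD$ along $j$ is $\cD_L\otimes L(s)$. By Lemma \ref{gauss}, the henselization of $L(s)$ at any $w_\rho$, or at any refinement, is a test field via $j$. Hence $j(\gamma)$ is unramified at all these valuations.

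Consider the value of $j(\gamma)$ at $w_\rho$, a class in $H^q(\kappa(\sigma))$. At a place with uniformizer $\varpi$, write it as $\alpha_0+\alpha_1\cup(\varpi)$ by (V1). The same expression gives $j(\gamma)$ at the corresponding refinement, so $\alpha_1=0$, again by (V1). By (V2) the value is a constant $\delta_\rho\in H^q(\kappa)$, and $\delta_\rho$ is also the value at the refinements $\sigma=0$ and $\sigma=\infty$.

We claim that $\delta_\rho$ does not depend on $\rho$. For each of our polynomials $h\in L[s]$, the function $\rho\mapsto w_\rho(h)$ is piecewise affine, with finitely many breaks, all rational. Let $\rho<\rho'$, with no break strictly between them. One monomial of $h$ dominates on this open interval. It is also the dominant monomial for the refinement $\sigma=0$ of $w_\rho$ and for the refinement $\sigma=\infty$ of $w_{\rho'}$. At both refinements, up to principal units,
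$$j(g_i)=u_it^{a_i}s^{b_i}$$
with the same $u_i\in\kappa^\times$. At both, the values of $t$ and $s$ form a basis of the value group. By (V1), $\delta_\rho=(u_1,\dots,u_q)=\delta_{\rho'}$, which proves the claim.

For $\rho\gg0$ the constant terms dominate, so $\delta_\rho=\gamma_L$. For $\rho\ll0$ the leading terms dominate, so $\delta_\rho$ comes from $H^q(K)$. \qed

\section{The odd symplectic subalgebra}\label{odd}

\subsection{The centre}
Let $(V,\omega)$ be a symplectic space over $\FF_p$ with basis $e_1,f_1,\dots,e_n,f_n$, where $\omega(e_i,f_i)=1$ and $n\ge4$. The Lie algebra $\fg=\fsp_{2n}$ is spanned by the operators
$$S_{uv}=\omega(u,\cdot)v+\omega(v,\cdot)u.$$
The formula $B(u,v)=S_{uv}^p-S_{uv}^{[p]}$ defines a symmetric bilinear form on $V$, whose entries freely generate the $p$-centre of $U(\fg)$. We regard $B$ as the generic point of $\fg^*$, and identify $\fg^*$ with $\fg$ by writing $B(u,v)=\omega(u,Av)$.

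We recall the theorems of Kac--Weisfeiler and Veldkamp, which hold for $Sp_{2n}$ when $p$ is odd (see \cite[\S 9]{J1} and \cite[\S 3]{BG}). The algebra $U(\fg)^G$ is the ring of symmetric polynomials in $\lambda_1^2,\dots,\lambda_n^2$, where the $\lambda_i$ are the standard coordinates on the dual of a Cartan subalgebra $\ft$. Together with the $p$-centre it generates the centre of $U(\fg)$, subject only to
\begin{equation}\label{veld}
\det(x\omega-B)=P(x^2),\qquad P(z)=\prod_{i=1}^n\big(z-\wp(\lambda_i)^2\big).
\end{equation}
The degree of $D(\fg)$ over its centre is $p^N$, with $N=n^2$.

Let $K$ be an extension of $K_0$. Equation (\ref{veld}) defines a smooth $K$-variety $X\subset\fg_K$, which is geometrically a regular semisimple orbit. Let $F=K(X)$, and let $D$ be the central simple $F$-algebra obtained from $D(\fg)$ by extension of scalars.

\subsection{Two polynomials}
Let $V'$ be spanned by the $e_i,f_i$ with $i\ge2$, and $V''$ by those with $i\ge3$. Put $\beta_1=B(e_1,e_1)$ and
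$$B'(u,v)=B(u,v)-B(e_1,u)B(e_1,v)/\beta_1,\qquad u,v\in V'.$$
Repeating this with $B'$ and $\beta_2=B'(e_2,e_2)$ gives a form $B''$ on $V''$. Define monic polynomials $Q,R$, of degrees $n-1$ and $n-2$, by
$$Q(x^2)=\det(x\omega-B'),\qquad R(x^2)=\det(x\omega-B'').$$

\begin{lemma}\label{free}
Let $a_1,\dots,a_{n-1},b_1,\dots,b_{n-2}$ be indeterminates. Then $X$ has a point over $K(a,b)$ at which $\beta_1=\beta_2=1$, $Q=\prod(z-a_i^2)$ and $R=\prod(z-b_j^2)$.
\end{lemma}

\proof Suppose that $B'$ is given, with eigenvalues $\pm a_i$. Extend it to $V$ by letting $B(e_1,e_1)=1$, $B(e_1,f_1)=0$, $B(e_1,V')=0$, $B(f_1,f_1)=\mu$, and $B(f_1,\cdot)=\psi$ on $V'$. If $\psi_i,\psi_i'$ are the coordinates of $\psi$ in a symplectic eigenbasis, then
$$\det(x\omega-B)=Q(x^2)\Big(x^2+\mu+\sum_i\frac{2a_i\psi_i\psi_i'}{x^2-a_i^2}\Big).$$
By partial fractions this can be made equal to any monic even polynomial of degree $2n$. Apply this step twice, starting from a diagonal $B''$. \qed

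\medskip
In particular $Q$ and $R$ are defined over $F$, and $Q$ is prime to $zPR$.

The matrix $M(x)=x\omega-B$ satisfies $M(-x)=M(x)^t$. Its principal minor obtained by deleting $f_1$ is $-\beta_1Q(x^2)$, and the one obtained by deleting $f_1$ and $f_2$ is $\beta_1\beta_2R(x^2)$. Let $h(x)$ be the minor obtained by deleting the row $f_1$ and the column $f_2$. Cramer's rule and the Desnanot--Jacobi identity give
\begin{gather}
\omega\big(e_1,(x-A)^{-1}e_1\big)=\beta_1Q(x^2)/P(x^2),\label{cramer}\\
\beta_1\beta_2P(x^2)R(x^2)\equiv-hh^*\pmod{Q(x^2)}.\label{jacobi}
\end{gather}

\subsection{A commutative subfield}
The stabilizer of $e_1$ is the odd symplectic Lie algebra of \cite{Proc,Sh}, the semi-direct product of $\fsp(V')$ with a Heisenberg algebra. We use its classical splitting by the oscillator representation to lift the roots of $Q$ and $R$ to $D$.

Let $\pm a_i$ and $\pm b_j$ now be the roots of $Q(x^2)$ and $R(x^2)$ in a separable closure of $F$. Let $\Sigma$ be the set of odd functions $\mu$ on these roots such that $\wp(\mu(\alpha))=\alpha$ for each root $\alpha$. It is a Galois set with $p^{2n-3}$ elements. The corresponding \'etale $F$-algebra $C$ is generated by the coefficients of $\prod(z-\mu_i^2)$ and $\prod(z-\nu_j^2)$, with the relations
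\begin{equation}\label{defC}
\prod\big(z-\wp(\mu_i)^2\big)=Q,\qquad\prod\big(z-\wp(\nu_j)^2\big)=R.
\end{equation}

\begin{lemma}\label{subfield}
The algebra $C$ is a field, and it embeds in $D$.
\end{lemma}

\proof Equations (\ref{defC}) define a finite \'etale cover of the open subset of $X$ where $\beta_1\beta_2\ne0$ and $Q(x^2)R(x^2)$ is separable. Its fibre over the point of Lemma \ref{free} is the spectrum of the field $K(\mu,\nu)$. So the cover is connected. Being smooth it is irreducible, and $C$ is a field.

Put $Z=S_{e_1e_1}$, and $H_u=S_{e_1u}$ for $u\in V'$. Then $[H_u,H_v]=\omega(u,v)Z$. Moreover $Z$ commutes with $\fsp(V')$ and with the $H_u$, and it is invertible since $Z^p=\beta_1$. Define
$$\phi(S_{uv})=S_{uv}-\tfrac12Z^{-1}(H_uH_v+H_vH_u),\qquad u,v\in V'.$$
These elements commute with $Z$ and with every $H_w$. Hence $[\phi(S),\phi(S')]=[S,\phi(S')]=\phi([S,S'])$, and $\phi$ extends to $U(\fsp(V'))$. The operators $S_{uu}$, $H_u$ and $Z$ on $V$ commute and have square zero, so in $D$,
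$$\phi(S_{uu})^p=B(u,u)-B(e_1,u)^2/\beta_1=B'(u,u).$$
By polarization, $\phi$ takes the generic form attached to the $p$-centre of $U(\fsp(V'))$ to $B'$. By (\ref{veld}) for $\fsp(V')$, the image of its Harish-Chandra centre satisfies the first relation in (\ref{defC}).

The same construction, applied to the $\phi(S_{uv})$, maps $U(\fsp(V''))$ to $D$ and gives the second relation. Its image is generated by elements of the image of $\phi$ and the inverse of one of them, so the two Harish-Chandra centres commute. We get an $F$-homomorphism from the field $C$ to $D$. \qed

\begin{proposition}\label{bound}
Let $L\supset F$ be a henselian valued field. If $b$ roots of $QR$ are integral, then $p^b$ divides $\capa(D_L)$.
\end{proposition}

\proof Let $I$ be the absolute Galois group of $L^{sh}$. Separating the integral roots from the others, we write $\Sigma=\Sigma_0\times\Sigma_\infty$ as an $I$-set, with $|\Sigma_0|=p^b$.

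Choose an $\FF_p$-linear section $\epsilon$ of $\wp$ on the residue field of the separable closure of $L$. For an integral root $\alpha$, exactly one solution of $\wp(\mu)=\alpha$ has residue $\epsilon(\bar\alpha)$. Since $I$ acts trivially on residues, these solutions form an $I$-fixed point of $\Sigma_0$. Thus $C\otimes L^{sh}$ has an idempotent generating an ideal of dimension $p^{-b}\dim C$.

By Lemma \ref{subfield}, $D$ is a free $C$-module. So this idempotent generates a right ideal of $D\otimes L^{sh}=M_m(\Delta)$ of dimension $p^{-b}\dim D$. The dimension of any right ideal is a multiple of $m^{-1}\dim D$, hence $p^b$ divides $m$. \qed

\section{A class of degree three}\label{class}

We now choose $K$. Let $k_1$ be an algebraic closure of the rational function field $k(d_1,\dots,d_n)$, and let $K=k_1((c))$. Put
$$\Lambda_i=d_i\sqrt c\quad(i\le4),\qquad\Lambda_i=d_i\quad(i>4),\qquad c_i=\Lambda_i^2\in K.$$
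Solve $\wp(\lambda_i)=\Lambda_i$ by $\lambda_i=-\sum_{j\ge0}\Lambda_i^{p^j}$ for $i\le4$, and in $k_1$ for $i>4$. The $\lambda_i^2$ lie in $K$ and are algebraically independent over $k$. This embeds $K_0$ in $K$, with $P=\prod(z-c_i)$. Note that $H^3(K)=0$, and that $1$ and $c$ represent the square classes of $K$. Define
$$\gamma=\big(c,\;Q(c_1)Q(c_2),\;Q(c_3)Q(c_4)\big)\in H^3(F).$$

\begin{proposition}\label{unram}
Let $L\supset F$ be henselian, with valuation $v$ trivial on $K$. If $QR$ has at most two integral roots, then $\gamma_L$ is unramified.
\end{proposition}

\proof We may suppose that $c$ is not a square in $L$. Let $\mathcal N\subset L^\times$ be the group of norms from the unramified extension $L(\sqrt c)$. It contains the squares and every unit with residue in $K^\times$. Its elements have {\it even} value, meaning value in twice the value group.

Let $\tilde Q$ be the monic factor of $Q$ whose roots are the integral roots. If a polynomial $f$ has no integral root and $z\in L$ is integral, then $f(z)/f(0)$ is a principal unit. Therefore
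$$\gamma_L=(c,g_1,g_2),\qquad g_1=\tilde Q(c_1)\tilde Q(c_2),\quad g_2=\tilde Q(c_3)\tilde Q(c_4).$$
If the four $\tilde Q(c_j)$ have even value, $\gamma_L$ is unramified. Otherwise we may suppose by symmetry that the value of $\tilde Q(c_1)$ is not even, and we show that $\gamma_L=0$.

Some root $z_1$ of $\tilde Q$ has residue $c_1$. If all the roots of $\tilde Q$ have residues in $K\setminus\{c_3,c_4\}$, then $g_2\in\mathcal N$ and we are done. So suppose that a second root $z_2$ has residue outside this set. Then $\tilde Q=(z-z_1)(z-z_2)$, both roots lie in $L$ by Hensel's lemma, and $R$ has no integral root. With $\tau=\beta_1\beta_2R(0)$, the congruence (\ref{jacobi}) gives
\begin{equation}\label{conics}
\big(z_1,\tau P(z_1)\big)=\big(z_2,\tau P(z_2)\big)=0.
\end{equation}
We have $z_1\sim c$ and $P(z_1)\in(z_1-c_1)\mathcal N$, so $z_1-c_1\in\tau\mathcal N$. Since $v(z_1-c_1)=v(\tilde Q(c_1))$, the value of $\tau$ is not even.

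If $\bar z_2=c_j$ with $j=3$ or $4$, the same argument gives $z_2-c_j\in\tau\mathcal N$. Then $g_1,g_2\in\tau\mathcal N$, and $\gamma_L=(c,\tau,\tau)=0$.

If $\bar z_2\notin K$, then $z_2$ and $P(z_2)$ are units. An element whose value is not even cannot be a norm from an unramified quadratic extension, so (\ref{conics}) forces $z_2=u^2$ with $u\in L$. Then $z_2-c_j=u^2-cd_j^2\in\mathcal N$ for $j=3,4$. Hence $g_2\in\mathcal N$, and again $\gamma_L=0$. \qed

\section{A point at infinity}\label{inf}

We keep the field $K$ of \S\ref{class}. Fix $r,l\ge0$. Let $\cF$ be obtained from $F$ by adjoining indeterminates $q_i,\eta_i$ for $N<i\le N+r$, and $T_1,\dots,T_l$. Put
$$\cD=D_{\cF}\otimes\bigotimes_{N<i\le N+r}\cW(q_i,\eta_i).$$

\begin{proposition}\label{point}
There is a $K$-embedding of $\cF$ in a field $L=\kappa((t))$, with $K\subset\kappa$, such that $\capa(\cD_L)=p^2$ and $\gamma_L\ne0$.
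\end{proposition}

The proof occupies this section. We construct a point of $X$ at which $\gamma$ does not vanish, and send it to infinity along the nilpotent orbit of type $(2n-4,4)$, which has codimension four in the nilpotent cone.

\subsection{An auxiliary field}
Choose a valuation on $k_1$, with value group $\QQ$, for which $d_1^2,d_2^2,d_3^2,d_4^2$ have values $2,0,0,-2$. Extend it to $k_1(\zeta_1,\zeta_2)$ by giving the indeterminates $\zeta_1,\zeta_2$ the values $\sqrt2$ and $-\sqrt3$. Let $E_0$ be the henselization, and let $E=E_0((c))\supset K$. Applying (V1) twice, we get
\begin{equation}\label{nonzero}
(c,\zeta_1,\zeta_2)\ne0\quad\text{in }H^3(E).
\end{equation}
The square classes of the differences $\zeta_i-d_j^2$ are those of their dominant terms:
$$\begin{array}{c|cccc}
 & j=1&j=2&j=3&j=4\\ \hline
i=1&\zeta_1&1&1&1\\
i=2&\zeta_2&\zeta_2&\zeta_2&1
\end{array}$$
Put $z_i=c\zeta_i$ and $Q_0=(z-z_1)(z-z_2)$. Since $z_i-c_j$ is a square for $j>4$, we find
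\begin{equation}\label{classes}
cP(z_i)\sim z_i,\qquad Q_0(c_1)Q_0(c_2)\sim\zeta_1,\qquad Q_0(c_3)Q_0(c_4)\sim\zeta_2.
\end{equation}
The valuations of $E$ play no further role.

\subsection{A symplectic operator}
In this subsection we regard $P$ and $Q_0$ as even polynomials in $x$, of degrees $2n$ and $4$. By (\ref{classes}) there is $w\in E[x]$, of degree at most three, such that
$$ww^*\equiv cP\pmod{Q_0}:$$
modulo $x^2-z_i$, take a suitable multiple of $x$. The polynomial $R_0=(ww^*-cP)/Q_0$ has degree $2n-4$.

Let $\res$ denote the coefficient of $x^{-1}$ in the expansion at infinity. On $H=E[x]/(P)$ consider the alternating form
$$\omega(f,g)=\res(f^*g\,Q_0/P).$$
Multiplication by $x$ is an element $y\in\fsp(H)$ with characteristic polynomial $P$. Let $\theta=w/Q_0\in H$. We consider two strings of vectors, to which we assign weights:
$$x^i\ \text{ of weight }2i-2n+5\quad(0\le i\le2n-5),\qquad x^i\theta\ \text{ of weight }2i-3\quad(0\le i\le3).$$
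Up to sign, $\omega(x^i,x^j)$, $\omega(x^i,x^j\theta)$ and $\omega(x^i\theta,x^j\theta)$ are
$$\res(x^{i+j}Q_0/P),\qquad\res(x^{i+j}w/P),\qquad\res(x^{i+j}R_0/P).$$
Counting degrees, we see that two of our vectors are orthogonal if the sum of their weights is negative. If the sum is zero, they pair nontrivially exactly when they lie in the same string. So they form a basis of $H$, and the increasing filtration by weight is self-dual. Its nonzero isotropic steps have dimensions $1,2,\dots,n-4,n-2,n$.

The operator $y$ sends each basis vector to the next one in its string, if there is one. The last vector $x^{2n-5}$ has maximal weight. The relation $Q_0\theta=w$ shows that $x^4\theta$ has weight at most $3$, because $x^3$ has weight $11-2n\le3$. Thus $y$ raises weights by at most two, and its part of degree two has Jordan type $(2n-4,4)$.

Let $E'=E(\sqrt c)$ and $P_j=\prod_{i\le j}(x-\Lambda_i)$. The ideals $(P_j)\subset H_{E'}$ are the orthogonals of a complete isotropic flag preserved by $y$.

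\begin{lemma}\label{opp}
One can choose $w$ so that each isotropic step of the weight filtration meets $(P_j)$ trivially, where $j$ is its dimension.
\end{lemma}

\proof For $j\le n-4$ the step consists of the polynomials of degree less than $j$, and there is nothing to prove. For $j=n-2$, respectively $j=n$, it consists of the $a+b\theta$ with $(\deg a,\deg b)$ at most $(n-4,0)$, respectively $(n-3,1)$. If such an element lies in $(P_j)$, then
$$aQ_0+bw=b'P_j,$$
with $\deg b'\le2$, respectively $\deg b'\le1$. Evaluating at the four roots $\pm\sqrt{z_i}$ of $Q_0$ gives a square linear system in the coefficients of $b$ and $b'$. It suffices that its determinant be nonzero.

We may replace $w$ by $\epsilon w\bmod Q_0$ whenever $\epsilon\epsilon^*\equiv1\bmod Q_0$. These $\epsilon$ form a torus with dense $E$-points and with geometric coordinates $\epsilon_i=\epsilon(\sqrt{z_i})$. The determinant is a Laurent polynomial in $\epsilon_1,\epsilon_2$. Expand it along the columns of $b$. The coefficient of $\epsilon_1$, respectively $\epsilon_1\epsilon_2$, is a single product of Vandermonde determinants and nonzero values of $w$ and $P_j$. So a general $\epsilon$ works for both $j$. \qed

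\medskip
Split the weight filtration by a symplectic basis. This identifies $H$ with $V_E$, grades $V$, and induces an even grading $\fg=\bigoplus\fg_i$ with $\fg_0=\fgl_1^{n-4}\times\fgl_2^2$. We write $G_{<0}$, $G_0$, $G_{\ge0}$ for the corresponding subgroups. We have $y\in X(E)$ and $y\in y_2+\fg_{\le0}$, where $y_2\in\fg_2$ has type $(2n-4,4)$. The centralizer of $y_2$ in $\fg$ has dimension $n+4=\dim\fg_0$ \cite[\S 3]{J2}, so
\begin{equation}\label{rich}
[\fg_{\ge0},y_2]=\fg_{>0}.
\end{equation}
By Lemma \ref{opp}, $y$ preserves a flag opposite to the weight filtration. It is therefore conjugate under $G_{<0}(E')$ to an element of $\fg_{\ge0}\cap(y_2+\fg_{\le0})$:
\begin{equation}\label{miura}
y=\Ad(u)(y_2+y_0),\qquad u\in G_{<0}(E'),\quad y_0\in\fg_0\otimes E'.
\end{equation}
Finally, $y_0$ is conjugate under $G_0(E')$ to a diagonal element $\Lambda'$, a signed permutation of $(\Lambda_1,\dots,\Lambda_n)$.

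\subsection{The embedding}
Let $\kappa$ be obtained from the function field $E(G)$ by adjoining $2r+l$ indeterminates, and let $L=\kappa((t))$. Let $g\in G(\kappa)$ be the generic point, and let $\chi\in G(L)$ act by $t^{-pi}$ on the vectors of weight $i$. Then
$$A=\Ad(g\chi)\,y$$
is a generic point of $X$, and defines an embedding of $F$ in $L$. Extend it to $\cF$ so that the $T_j$, and the $q_i$ and $t^{2p}\eta_i$ for $i>N$, are the new indeterminates.

Let $f=(g\chi)^{-1}e_1\in H_L$. By (\ref{cramer}) and the definition of the form on $H$,
$$\beta_1Q(x^2)\equiv ff^*\,Q_0(x^2)\pmod{P(x^2)}.$$
So for $j\le4$, the quotient $\beta_1Q(c_j)/Q_0(c_j)$ is a norm from $L(\sqrt c)$. By (\ref{classes}), $\gamma_L=(c,\zeta_1,\zeta_2)$. Since $\kappa$ is rational over $E$, it follows from (\ref{nonzero}) that $\gamma_L\ne0$.

\subsection{The capacity}
We may compute over the unramified extension $L(\sqrt c)$, where $D$ has canonical coordinates. Let $\ft\oplus\fn\subset\fg_{\ge0}$ be a Borel subalgebra. The opposite unipotent group is $U^-=G_{<0}\,U_0^-$, where $U_0^-\subset G_0$ has dimension two. Choose coordinates $q_1,\dots,q_{N-2}$ on $G_{<0}$ and $q_{N-1},q_N$ on $U_0^-$, defined over $\FF_p$. The points $A\in\Ad(h)(\Lambda'+\fn)$, for $h\in U^-$, form an open affine space in $X_{K(\sqrt c)}$. Its coordinates are the $q_i$ and the functions $\eta_i$ defined by
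$$\sum\eta_i\,dq_i=\pm\langle A,dh\,h^{-1}\rangle.$$

Twisted differential operators on the big cell $U^-$ of the flag variety give a homomorphism $U(\fg)\to A_N(K(\sqrt c))$. We take for its parameter the signed permutation $\lambda'$ of $\lambda$ with $\wp(\lambda')=\Lambda'$, so that it has the prescribed Harish-Chandra character. On the $p$-centre it is the pull-back by the twisted moment map \cite[\S\S 1.3, 2.3, 3.1]{BMR}, which for the right choice of sign is the inclusion of our chart. After localization it is a homomorphism between central simple algebras of the same degree. Hence
$$D\otimes F(\sqrt c)\simeq\bigotimes_{i\le N}\cW(q_i,\eta_i).$$

We now evaluate these coordinates at our point. By (\ref{miura}),
$$A=\Ad(g')(t^{-2p}y_2+y_0),\qquad g'=g\,\chi u\chi^{-1}\equiv g\pmod t.$$
Since the reduction of $g'$ is generic, $g'=g_-g_+$ for integral points $g_-$ of $G_{<0}$ and $g_+$ of $G_{\ge0}$. Put $A_1=\Ad(g_+)(t^{-2p}y_2+y_0)\in\fg_{\ge0}$. Its component in $\fg_0$ is the conjugate of $\Lambda'$ by an integral point of $G_0$ with generic reduction. It is therefore integral, and lies in $\Ad(h_0)(\Lambda'+\fn)$ for an integral point $h_0$ of $U_0^-$. So $A$ lies in the chart, with $h=g_-h_0$, and
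$$\pm\sum\eta_i\,dq_i=\langle A_1,g_-^{-1}dg_-\rangle+\langle A_1,dh_0\,h_0^{-1}\rangle.$$
The first term involves only the component of $A_1$ in $\fg_{>0}$, and the second only its component in $\fg_0$.

For $i=N-1,N$, it follows that $q_i$ and $\eta_i$ are integral. These two factors $\cW(q_i,\eta_i)$ are Azumaya over the valuation ring, so they split over $L^{sh}$.

For $i\le N-2$, the elements $q_i$ and $t^{2p}\eta_i$ are integral. Their residues are the pull-backs of a coordinate system on $G_{<0}\times\fg_{>0}$ by the map
$$g_-g_+\mapsto\big(g_-,\Ad(g_+)y_2\big),$$
which is smooth by (\ref{rich}). Together with the residues for $i>N$, they have linearly independent differentials. So they are $p$-independent in the residue field of $L^{sh}$.

In the tensor product of the factors with $i\ne N-1,N$, consider the order generated by the $\mathsf x_i$ and $t^2\mathsf y_i$ over the valuation ring of $L^{sh}$. Modulo $t$ it is commutative, and is obtained by adjoining $p$-th roots of these $p$-independent residues. So its reduction is a field, and the tensor product is a division algebra over $L^{sh}$. We conclude that $\capa(\cD_L)=p^2$. This proves Proposition \ref{point}. \qed

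\section{The counterexamples}\label{concl}

\subsection{Type $C$}

\begin{theorem}\label{main}
For $n\ge4$ and every odd $p$, the skew field $D(\fsp_{2n})$ is not stably Weyl over $K_0$.
\end{theorem}

\proof Suppose that it is. Extending scalars from $K_0$ to the field $K$ of \S\ref{class}, we find that for some $r,l$ the algebra $\cD$ of \S\ref{inf} is $K$-isomorphic to some $D_{r',l'}(K)$. Take $m=p^2$ in \S\ref{obs}. For any test field $L$, the capacity of $D_L$ divides that of $\cD_L$, so it is at most $p^2$. By Proposition \ref{bound}, $QR$ has at most two integral roots, and by Proposition \ref{unram}, $\gamma_L$ is unramified. Since $H^3(K)=0$, Theorem \ref{obstruction} shows that $\gamma$ vanishes over every test field $\kappa((t))$. This contradicts Proposition \ref{point}. \qed

\rem The centre of $D(\fsp_{2n})$ is rational over $K_0$, in agreement with \cite[Theorem 0.2]{CKPR}. Indeed $e_1$ is a cyclic vector for a general $A\in X$. By (\ref{cramer}), the pair $(A,e_1)$ is uniquely isomorphic to $(y,1)$ in the model $H$ of \S\ref{inf}, with $\beta_1Q$ in place of $Q_0$. Choosing a symplectic basis of this model, we see that $X$ is birational to the product of $\BA^n$ with the stabilizer of $e_1$, which is a rational variety.

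\rem By Premet's reduction modulo $p$, Theorem \ref{main} implies that the conjecture fails for $\fsp_{2n}$, $n\ge4$, in characteristic zero. This recovers part of the theorem of \cite{Ga}.

\subsection{The other types}
The argument of \cite{CKPR,Pr} can be arranged so that $p$ need not be large.

\begin{corollary}
Let $G$ be simple and simply connected, not of type $A_n$, $C_2$, $C_3$ or $G_2$. If $p$ is good for $G$, then $D(\fg)$ is not stably Weyl over $K_0$.
\end{corollary}

\proof By Theorem \ref{main} we may suppose that $G$ is not of type $C$. By Veldkamp's theorem \cite{BG}, the centre of $D(\fg)$ is $K_0(X)$, where $X$ is the fibre of the coadjoint quotient over $\wp(\lambda)$. Over $k(\ft^*)$ we have $X\simeq G/T$. So geometrically $X$ has only constant units, and its Picard group is the weight lattice $\Pi$, on which the Galois group acts through the Weyl group $W$.

If $D(\fg)$ is stably Weyl over $K_0$, some $X\times\BA^a$ has an open subset $U$ in common with an affine space. Over the separable closure, $U$ has trivial Picard group. Its units modulo constants form the permutation lattice $\Pi_2$ on the components of codimension one of its complement in the affine space. Taking divisors on $X\times\BA^a$ gives an exact sequence
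$$0\to\Pi_2\to\Pi_1\to\Pi\to0,$$
where $\Pi_1$ is also a permutation lattice. Permutation lattices have no $H^1$, so taking invariants under the kernel of the map to $W$ gives such a sequence of $W$-lattices. By \cite[Theorem 0.4]{CKPR}, one exists only in types $A_n$, $C_n$ and $G_2$. \qed

\medskip
\noindent{\it Question}: The class $\gamma$ uses four pairs of eigenvalues, and says nothing in lower rank. Is $D(\fsp_6)$ a Weyl skew field over $K_0$?

\end{document}
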